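\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\title{Stable Existence of Flat Torsion Free Connections\\ on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which closed manifolds are direct factors of closed affine manifolds, real or complex: they are exactly those whose stable tangent bundle is a flat real, respectively flat complex, vector bundle. If $M$ is stably parallelizable of dimension $m$, then $M\times T^{m+2}$ is affine with diagonal holonomy, and for even $m$ the product of $M$ with $2m+2$ copies of an Inoue surface is complex affine. It follows that every finite aspherical complex is a retract of a closed aspherical complex affine manifold. We also settle a conjecture of Zung and Minh on totally hyperbolic actions. The main tool is a single vector field on $\R^n$ to which every closed two-sided immersed hypersurface can be made transverse.
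\end{abstract}

\section{Introduction}

Every almost complex structure $J$ is parallel for some connection, and $J$ is integrable precisely when such a connection can be chosen without torsion. Yau's problem \cite[Problem~52]{Y} thus asks whether, on a closed manifold of dimension at least six, torsion can always be removed by changing $J$ and the connection. The case of the six-sphere was recently answered in the affirmative \cite{AC,E}. The same question can be asked for flat connections, with or without $J$, where it goes back to Benz\'ecri \cite{Bz} and Milnor \cite{Mi}. A flat torsion free connection is an affine structure, and together with a parallel $J$ it is a complex affine structure. One would like to know what the absence of torsion says about a closed manifold, beyond the flatness of its tangent bundle.

Many restrictions are known. Wilson \cite{W} showed that no $J$ on $S^6$ satisfies $\nabla_{JX}J=J\nabla_XJ$ when $\nabla$ is the Levi-Civita connection of the round metric. For flat connections, the developing map shows that no closed simply connected manifold is affine, even if it is parallelizable. The only closed orientable affine surface is the torus \cite{Bz}, and the compact complex affine surfaces form a short list \cite{IKO}. Fried, Goldman and Hirsch \cite{FGH} developed a structure theory for closed affine manifolds with nilpotent holonomy.

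General existence theorems are scarce, and they typically modify the manifold first. Taubes \cite{T} produced anti-self-dual metrics, and hence complex twistor spaces, from every closed oriented four-manifold after connected sums, and Kapovich \cite{K} did the same for flat conformal structures on spin four-manifolds. For products there are special families, such as the complex structures on intersections of quadrics and their products with a circle \cite{BM}, and on certain products with $S^4$ \cite{GTY1,GTY2}. The work closest to ours is Benoist's study of structures with diagonal holonomy \cite{Be}. Among his examples are real projective structures on the product of a surface with a circle, obtained from surfaces transverse to a diagonal flow; see also \cite{CG}.

Here we show that, in every dimension, torsion can be removed from a flat connection after taking a product. A closed manifold $M$ is a direct factor of a closed affine manifold if and only if $TM$ is stably flat, and the same holds in the complex case, see Theorem~\ref{thm;main}. When $M$ is stably parallelizable of dimension $m$, the second factor is particularly simple: $M\times T^{m+2}$ is affine, and for even $m$ the manifold $M\times Y^{2m+2}$ is complex affine, where $Y$ is one fixed Inoue surface, see Theorem~\ref{thm;par}. This applies to all homotopy spheres, all closed orientable three-manifolds, and all closed hypersurfaces of Euclidean space. For simply connected $M$ the hypothesis is also necessary.

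It follows that closed affine manifolds, even those with abelian holonomy, are topologically as complicated as finite complexes. For instance, $\pi\times\Z^6$ is the fundamental group of such a manifold for every finitely presented group $\pi$. Since tori and Inoue surfaces are aspherical, we also obtain affine and complex affine versions of the reflection group trick of Davis, see Corollaries~\ref{cor;groups} and~\ref{cor;asph}. Another application concerns the conjecture of Zung and Minh \cite[Section~5]{ZM} that every closed $m$-manifold carries a totally hyperbolic action of $\R^m$. We prove it for stably parallelizable manifolds and show that it fails for all other simply connected ones, see Theorem~\ref{thm;ZM}. These results do not settle Yau's problem itself. The second factor cannot be dropped from our statements, and flatness forces the real Chern classes to vanish.

Two ingredients are borrowed. Building a geometric structure from a closed transversal to a diagonal action is the method of \cite{Be,BM}. Making a tube domain compact by means of an algebraic unit is due to Inoue \cite{I}, and Battisti and Oeljeklaus \cite{BO} have combined such units with the method of \cite{BM}. The new step is Theorem~\ref{thm;trans}, which shows that transversals exist in abundance. It is similar in spirit to the use of finely scattered gradient-like dynamics by Honda and Huang \cite{HH} in contact topology, although the proof here is elementary.

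The paper is arranged as follows. In Section~\ref{sec;flat} we recall flat structures and the necessary condition on the tangent bundle, and we define the transversals to be used, called slices. A slice gives an affine structure on the product with a torus. In Section~\ref{sec;inoue} we show that it also gives a complex affine structure on the product with Inoue surfaces.

In Section~\ref{sec;grid} we introduce a periodic vector field on $\R^n$ and prove that any closed two-sided immersed hypersurface can be made transverse to it. In Section~\ref{sec;dev} we turn such hypersurfaces into slices, and deduce the main theorems and their corollaries. Section~\ref{sec;actions} treats totally hyperbolic actions.

\section{Flatness} \label{sec;flat}

All manifolds are smooth, and $M$ always denotes a closed connected manifold of dimension $m\geq1$.

An \emph{affine structure} on a manifold $X$ is an atlas whose transition maps are locally affine, or equivalently a flat torsion free connection $\nabla$ on $TX$. A \emph{complex affine structure} is an atlas in $\CC^d$ whose transition maps are locally complex affine, or equivalently such a $\nabla$ together with an almost complex structure $J$ satisfying $\nabla J=0$. In particular, $J$ is then strongly integrable with respect to $\nabla$ in the sense of \cite{W}.

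We construct these structures from developing maps. Suppose $\widetilde X\to X$ is a Galois covering, and $D\colon\widetilde X\to\R^d$ is a local diffeomorphism which is equivariant for a homomorphism from the deck group to the affine group. Then the local restrictions of $D$ form an affine atlas on $X$, and the homomorphism gives its holonomy. The same applies to complex affine and real projective structures.

\begin{defn}
We say $TM$ is \emph{stably flat} if for some $s\geq0$ the bundle $E=TM\oplus\R^s$ has a flat connection. We say $TM$ is \emph{stably complex flat} if some such $E$ has a flat connection and a parallel complex structure.
\end{defn}

\begin{lem} \label{lem;nec}
If $M\times F$ is affine for some non-empty manifold $F$, then $TM$ is stably flat. If $M\times F$ is complex affine, then $TM$ is stably complex flat.
\end{lem}

\begin{proof}
The restriction of $T(M\times F)$ to $M\times\{\mathrm{pt}\}$ is $TM\oplus\R^{\dim F}$.
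\end{proof}

Let $V$ be a finite dimensional real vector space, possibly zero, and let $\lambda\colon\R^N\to\R$ be linear. The group $\R^N$ acts linearly on $\R^N\oplus V$ by
\begin{gather} \label{eq;action}
t\cdot(x,v)=\big(e^{t_1}x_1,\ldots,e^{t_N}x_N,\,e^{\lambda(t)}v\big),
\end{gather}
and this action commutes with $\operatorname{GL}(V)$.

\begin{defn} \label{defn;slice}
Let $P$ be a closed manifold, $\widetilde P\to P$ a Galois covering with group $\pi$, $\rho\colon\pi\to\operatorname{GL}(V)$ a representation, and $A\subset\R^N$ a linear subspace. A \emph{slice} on $P$ is a smooth map $(x,v)\colon\widetilde P\to\R^N\oplus V$, with $x$ invariant under $\pi$ and $v$ equivariant for $\rho$, such that
\begin{gather*}
\Phi\colon\ \widetilde P\times A\to\R^N\oplus V,\qquad \Phi(p,t)=t\cdot\big(x(p),v(p)\big),
\end{gather*}
is a local diffeomorphism.
\end{defn}

Since $\Phi$ is $A$-equivariant, it is enough to check this condition at $t=0$. It implies
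\begin{gather} \label{eq;dim}
\dim P+\dim A=N+\dim V.
\end{gather}
A slice may meet an orbit of $A$ many times, and the functions $x_i$ may change sign. Both freedoms are essential below. When $V=0$ we take $\widetilde P=P$.

\begin{lem} \label{lem;real}
Suppose $P$ has a slice, and let $k=\dim A$. Then $P\times T^k$ has an affine structure, whose holonomy is $\operatorname{Id}\oplus\rho$ on $\pi$ and diagonal on $\pi_1\big(T^k\big)$. If $V=0$ and $(1,\ldots,1)\in A$, then $P\times T^{k-1}$ has a real projective structure.
\end{lem}

\begin{proof}
For any lattice $\Lambda\subset A$, the map $\Phi$ is equivariant for $\pi\times\Lambda$, so it is a developing map for $P\times(A/\Lambda)$. In the second case the line through $(1,\ldots,1)$ acts by positive scalars. If $A'$ is a complement to this line in $A$, then $\Phi$ induces an $A'$-equivariant local diffeomorphism $P\times A'\to\R\mathrm{P}^{N-1}$, and we divide by a lattice in $A'$.
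\end{proof}

\begin{ex} \label{ex;sphere}
Let $N=1$, $A=\R$ and $\lambda(t)=t$, and let $\pi$ be trivial. The inclusion of the unit sphere in $\R\oplus V$ is a slice, and Lemma~\ref{lem;real} gives the usual Hopf manifold.
\end{ex}

\section{Inoue surfaces} \label{sec;inoue}

Fix a matrix $B\in\operatorname{SL}(3,\Z)$ with one real eigenvalue $\alpha>1$ and two non-real eigenvalues $\beta$, $\overline\beta$, for example the companion matrix of $z^3-z-1$. In suitable coordinates $\R^3=\R\times\CC$, the map $B$ is $(a,b)\mapsto(\alpha a,\beta b)$, and $\Z^3$ becomes a lattice $\Lambda_B\subset\R\times\CC$ preserved by this map. Choose $\kappa\in\CC$ with $e^{\kappa\log\alpha}=\beta$.

Let $G$ be the group of complex affine transformations of $\CC^2$ of the form
\begin{gather*}
(z,w)\mapsto\big(e^tz+a,\,e^{\kappa t}w+b\big),\qquad(a,b,t)\in\R\times\CC\times\R.
\end{gather*}
The elements with $(a,b)\in\Lambda_B$ and $t\in\Z\log\alpha$ form a discrete cocompact subgroup $\Gamma$. The group $G$ acts simply transitively on $\{\operatorname{Im}z>0\}$, so that
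\begin{gather*}
Y=\Gamma\backslash G\cong\Gamma\backslash\{\operatorname{Im}z>0\}
\end{gather*}
is a compact complex affine surface. This is one of Inoue's surfaces \cite{I}. It is a $T^3$-bundle over the circle, and in particular it is aspherical.

We will use the action of $G$ on all of $\CC^2$. The translations in $G$ account for every real coordinate except $\operatorname{Im}z$, which is multiplied by $e^t$ exactly as in equation~\eqref{eq;action}.

\begin{thm} \label{thm;complex}
Suppose $P$ is even dimensional and has a slice in $\R^N\oplus V$, where $V$ is a complex vector space and $\rho$ is complex linear. Then $P\times Y^N$ has a complex affine structure, whose holonomy on $\pi$ is $\operatorname{Id}\oplus\rho$.
\end{thm}

\begin{proof}
By equation~\eqref{eq;dim} the codimension of $A$ in $\R^N$ is an even number $2q$. Choose a surjective real linear map $L\colon\R^N\to\CC^q$ with kernel $A$. For $g=(g_1,\ldots,g_N)\in G^N$ write $g_j=(a_j,b_j,t_j)$ and $t=(t_1,\ldots,t_N)$. Since $g\mapsto t$ is a homomorphism, the formula
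\begin{gather*}
g\cdot(\zeta,u_1,\ldots,u_N,v)=\big(\zeta+Lt,\,g_1u_1,\ldots,g_Nu_N,\,e^{\lambda(t)}v\big)
\end{gather*}
defines a complex affine action of $G^N$ on $\CC^q\times\big(\CC^2\big)^N\times V$. It commutes with the action of $\pi$ on the last factor. Define a map $D$ on $\widetilde P\times G^N$ by
\begin{gather*}
D(p,g)=g\cdot\big(0,(ix_1(p),0),\ldots,(ix_N(p),0),v(p)\big).
\end{gather*}
By construction $D$ is equivariant for $\pi\times G^N$, where $G^N$ acts on itself from the left. Explicitly,
\begin{gather} \label{eq;D}
D(p,g)=\Big(Lt,\ \big(a_j+ie^{t_j}x_j(p),\,b_j\big)_{j=1}^N,\ e^{\lambda(t)}v(p)\Big).
\end{gather}

The source and target of $D$ have the same dimension, by equation~\eqref{eq;dim}. Suppose the tangent vector $\big(\dot p,\dot a,\dot b,\dot t\,\big)$ at $(p,1)$ lies in the kernel of $dD$. The components $\operatorname{Re}z_j$ and $w_j$ give $\dot a=\dot b=0$, and the first component gives $\dot t\in A$. The remaining components are $d\Phi\big(\dot p,\dot t\,\big)$, so $\dot p=\dot t=0$. By equivariance $D$ is a local diffeomorphism everywhere. It is therefore a developing map for the quotient of $\widetilde P\times G^N$ by $\pi\times\Gamma^N$, which is $P\times Y^N$.
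\end{proof}

\begin{ex} \label{ex;evensphere}
Taking $V=\CC^n$ in Example~\ref{ex;sphere} shows that $S^{2n}\times Y$ is complex affine for every $n\geq1$. It is the quotient by $\Gamma$ of the complement of the real subspace $\{\operatorname{Im}z=0,\ v=0\}$ in $\CC^2\times\CC^n$.
\end{ex}

\section{The grid field} \label{sec;grid}

\begin{defn}
The \emph{grid field} on $\R^n$, with coordinates $\theta_1,\ldots,\theta_n$, is
\begin{gather*}
\xi=\sum_{j=1}^n\sin(\pi\theta_j)\frac{\partial}{\partial\theta_j}.
\end{gather*}
If $\theta\colon W\to\R^n$ is a local diffeomorphism, we write $\xi_\theta$ for the pullback of $\xi$ to $W$.
\end{defn}

Along $\xi$ each coordinate moves from an even integer towards an adjacent odd one, so no orbit leaves a unit cube. This lets us approximate any slowly varying function by one which does not decrease along $\xi$. The difficulty is to do so without changing the topology of the level sets, and for this we use an explicit formula.

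For $k\in\Z$ let $I_k=\{k\}$ if $k$ is even, and $I_k=\{k-1,k+1\}$ if $k$ is odd. For a function $u$ on $\R^n$ and $c\in\Z^n$ put
\begin{gather*}
\widehat u(c)=\max\big\{u(y)\,|\,y\in I_{c_1}\times\cdots\times I_{c_n}\big\}.
\end{gather*}
If $e_j$ denotes the $j$-th basis vector, then
\begin{gather} \label{eq;max}
\widehat u(c)=\max\big\{\widehat u(c-e_j),\,\widehat u(c+e_j)\big\}\qquad\text{whenever $c_j$ is odd}.
\end{gather}
Fix a smooth non-decreasing function $\eta\colon[0,1]\to[0,1]$ which equals $0$ near $0$ and equals $1$ near $1$. Let $\varphi(s)=\eta(s+1)$ on $[-1,0]$, let $\varphi(s)=1-\eta(s)$ on $[0,1]$, and let $\varphi=0$ elsewhere. The integer translates of $\varphi$ form a smooth partition of unity on $\R$. Define the smooth function
\begin{gather*}
u^\sharp(\theta)=\sum_{c\in\Z^n}\widehat u(c)\prod_{j=1}^n\varphi(\theta_j-c_j).
\end{gather*}

\begin{lem} \label{lem;sharp}
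Let $Q(\theta)=\theta+[-2,2]^n$.
\begin{itemize}\itemsep=0pt
\item[$(1)$] The number $u^\sharp(\theta)$ depends only on the restriction of $u$ to $Q(\theta)$, and is a convex combination of values of this restriction.
\item[$(2)$] We have $\xi u^\sharp>0$ at every point where $du^\sharp\neq0$.
\item[$(3)$] If $u$ is non-decreasing in the $j$-th variable on $Q(\theta)$, then $\partial_ju^\sharp(\theta)\geq0$. If it is non-increasing in that variable on $Q(\theta)$, then $\partial_ju^\sharp(\theta)\leq0$.
\end{itemize}
\end{lem}

\begin{proof}
Only those $c$ with $|c_j-\theta_j|<1$ for all $j$ contribute to $u^\sharp(\theta)$, which gives (1). If $k\leq\theta_j\leq k+1$ with $k\in\Z$, then
\begin{gather} \label{eq;partial}
\partial_ju^\sharp(\theta)=\eta'(\theta_j-k)\sum_{c\,:\,c_j=k}\big(\widehat u(c+e_j)-\widehat u(c)\big)\prod_{i\neq j}\varphi(\theta_i-c_i).
\end{gather}
By equation~\eqref{eq;max}, all differences in this sum are non-negative when $k$ is even and non-positive when $k$ is odd. Hence $\sin(\pi\theta_j)\,\partial_ju^\sharp\geq0$ for every $j$. If $\partial_ju^\sharp(\theta)\neq0$ then $\eta'(\theta_j-k)\neq0$, so $\theta_j$ is not an integer and this inequality is strict. This proves (2).

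For (3), consider a term of equation~\eqref{eq;partial} with non-zero weight, and let $b$ be whichever of $c$ and $c+e_j$ has odd $j$-th coordinate. The points used to define $\widehat u(b)$ and $\widehat u(b\pm e_j)$ all lie in $Q(\theta)$, and those for $b+e_j$ are the translates by $2e_j$ of those for $b-e_j$. If $u$ is non-decreasing in the $j$-th variable, then equation~\eqref{eq;max} gives
\begin{gather*}
\widehat u(b-e_j)\leq\widehat u(b)=\widehat u(b+e_j),
\end{gather*}
so the term is non-negative. If $u$ is non-increasing, then $\widehat u(b-e_j)=\widehat u(b)\geq\widehat u(b+e_j)$, so the term is non-positive.
\end{proof}

\begin{thm} \label{thm;trans}
Let $\iota\colon W\to\R^n$ be a local diffeomorphism, and let $f\colon W\to\R$ be a smooth function such that $K=f^{-1}([-1,1])$ is compact and contains no critical point of $f$. Then $\iota$ is homotopic, through local diffeomorphisms, to a local diffeomorphism $\theta$ such that
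\begin{gather*}
\xi_\theta f>0\qquad\text{along }f^{-1}(0).
\end{gather*}
\end{thm}

\begin{proof}
Write $\partial_j$ for the coordinate vector fields of $\iota$. Choose $\delta>0$ such that $\max_j|\partial_jf|>2\delta$ on $K$. Let $\chi\colon\R\to\R$ be a smooth function which vanishes on $[-2\delta,2\delta]$ and satisfies $s\chi(s)>0$ for $|s|>2\delta$. The vector field
\begin{gather*}
Z=\sum_j\chi(\partial_jf)\,\partial_j
\end{gather*}
satisfies $Zf>0$ on $K$.

By compactness, for all large $R$ every point $p\in K$ has a neighborhood $Q_p$ which $R\iota$ maps diffeomorphically onto $R\iota(p)+(-3,3)^n$. We take $R$ so large that, in addition,
\begin{gather} \label{eq;small}
|f-f(p)|<\tfrac14\qquad\text{and}\qquad|\partial_jf-\partial_jf(p)|<\delta\qquad\text{on }Q_p,
\end{gather}
for all $p\in K$ and all $j$. Using $R\iota$ as coordinates on $Q_p$, define $F=f^\sharp$ near $p$. Two local inverses of $R\iota$ which are defined on cubes and agree at one point agree on the intersection of the cubes. So by Lemma~\ref{lem;sharp}(1), these local definitions give a smooth function $F$ on a neighborhood of $K$, and $|F-f|<\frac14$ on $K$.

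If $\chi(\partial_jf(p))\neq0$, then by equation~\eqref{eq;small} the function $\partial_jf$ has the sign of $\chi(\partial_jf(p))$ throughout $Q_p$. Lemma~\ref{lem;sharp}(3) then gives $\chi(\partial_jf)\,\partial_jF\geq0$ at $p$. Summing over $j$, we have
\begin{gather*}
ZF\geq0\qquad\text{on }K.
\end{gather*}

By Sard's theorem $F$ has a regular value $a$ with $|a|<\frac14$. Consider the functions
\begin{gather*}
F_s=(1-s)f+s(F-a),\qquad0\leq s\leq1,
\end{gather*}
on $K$. Since $|F_s-f|<\frac12$, their zero sets lie in the compact subset $\big\{|f|\leq\frac12\big\}$ of the interior of $K$. Zero is a regular value of $F_s$ for $s<1$ because $ZF_s\geq(1-s)Zf>0$, and for $s=1$ by the choice of $a$. The zero sets therefore form a smooth family of closed cooriented hypersurfaces. By the isotopy extension theorem there is a compactly supported isotopy $\Psi_s$ of $W$, starting at the identity, which carries $\{f=0\}$ to $\{F_s=0\}$ and respects the coorientations.

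By Lemma~\ref{lem;sharp}(2) we have $\xi_{R\iota}F>0$ along $\{F_1=0\}$. Hence $\theta=R\iota\circ\Psi_1$ satisfies $\xi_\theta f>0$ along $f^{-1}(0)$, and the maps $(1-s+sR)\,\iota\circ\Psi_s$ give the required homotopy.
\end{proof}

\section{The developing map} \label{sec;dev}

The grid field is induced by a diagonal linear flow. Indeed, for $\theta\in\R^n$ define $x(\theta)\in\R^{2n}$ by
\begin{gather} \label{eq;x}
x_{2j-1}=\cos(\pi\theta_j/2),\qquad x_{2j}=\sin(\pi\theta_j/2).
\end{gather}
Multiplying $x_{2j}$ by $e^{\pi\tau}$ multiplies $\tan(\pi\theta_j/2)$ by $e^{\pi\tau}$, and this is the flow of $\sin(\pi\theta_j)\,\partial/\partial\theta_j$ for time $\tau$. Accordingly we let $A\subset\R^{2n}$ be the subspace of dimension $n+1$ consisting of the vectors
\begin{gather} \label{eq;A}
t=(s_1,\,s_1+\pi\tau,\ \ldots,\ s_n,\,s_n+\pi\tau),\qquad(s,\tau)\in\R^n\times\R.
\end{gather}

Now let $\theta\colon W\to\R^n$ be a local diffeomorphism with $W$ connected. Let $U$ be the total space of a flat vector bundle over $W$, with fiber $V$ and holonomy $\rho$. The flat connection lifts $\xi_\theta$ to a horizontal vector field on $U$, which we denote by the same symbol. Let $\mathcal E$ be the Euler vector field of $U$, which generates scalar multiplication in the fibers.

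\begin{lem} \label{lem;slice}
Let $P\subset U$ be a closed hypersurface which is transverse to $\xi_\theta+\mu\mathcal E$ for some $\mu\in\R$. Then $P$ has a slice in $\R^{2n}\oplus V$, with representation $\rho$ and with $A$ given by equation~\eqref{eq;A}.
\end{lem}

\begin{proof}
The manifold $U$ is covered by $\widetilde W\times V$, where $\widetilde W$ is the universal cover of $W$. Let $\widetilde P$ be the preimage of $P$, let $v\colon\widetilde P\to V$ be the projection, and let $x$ be given by equation~\eqref{eq;x}. Put $\lambda(t)=\mu(t_2-t_1)/\pi$, so that $\lambda=\mu\tau$ on $A$.

In the $j$-th coordinate plane of $\R^{2n}$, away from the origin, use as local coordinates the logarithm of the radius and $2/\pi$ times the angle. Listing first the radial coordinates, then the angular ones, and then $V$, the differential of $\Phi$ at $(p,0)$ is
\begin{gather} \label{eq;dPhi}
d\Phi(\dot p,\dot s,\dot\tau)=\Big(\big(\dot s_j+\pi\dot\tau\sin^2(\pi\theta_j/2)\big)_{j=1}^n,\ \ d\theta(\dot p)+\dot\tau\xi,\ \ dv(\dot p)+\mu\dot\tau v\Big).
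\end{gather}
The functions $(\theta,v)$ are local coordinates on $\widetilde W\times V$, and the last two entries are the components of $\dot p+\dot\tau(\xi_\theta+\mu\mathcal E)$. If they vanish, then $\dot p=0$ and $\dot\tau=0$ by transversality, and the first entry is then $\dot s$. So $d\Phi$ is injective. Its source and target both have dimension $2n+\dim V$.
\end{proof}

\begin{thm} \label{thm;par}
Let $M$ be a closed stably parallelizable manifold of dimension $m$. Then $M$ has a slice in $\R^{2m+2}$, with $V=0$, and
\begin{itemize}\itemsep=0pt
\item[$(1)$] $M\times T^{m+2}$ has an affine structure with diagonal holonomy;
\item[$(2)$] $M\times T^{m+1}$ has a real projective structure;
\item[$(3)$] if $m$ is even, $M\times Y^{2m+2}$ has a complex affine structure.
\end{itemize}
\end{thm}

For odd $m$, part (3) applies to $M\times S^1$.

\begin{proof}
Let $n=m+1$. The bundle $TM\oplus\R$ is stably trivial and has rank greater than $m$, so it is trivial. Hirsch's theorem \cite{Hi} states that every bundle monomorphism $TM\to M\times\R^{m+1}$ is homotopic, through monomorphisms, to the differential of an immersion. Thus $M$ immerses in $\R^n$ with trivial normal bundle, and a tubular neighborhood gives a local diffeomorphism $\iota\colon M\times\R\to\R^n$.

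Apply Theorem~\ref{thm;trans} with $W=M\times\R$ and $f$ the second projection. We obtain $\theta$ such that $\xi_\theta$ is transverse to $M\times\{0\}$. Lemma~\ref{lem;slice}, with $V=0$, gives a slice on $M$ with $N=2m+2$ and $\dim A=m+2$. Since $(1,\ldots,1)\in A$, the three statements follow from Lemma~\ref{lem;real} and Theorem~\ref{thm;complex}.
\end{proof}

We come to the general case.

\begin{thm} \label{thm;main}
Let $M$ be a closed manifold of dimension $m$.
\begin{itemize}\itemsep=0pt
\item[$(1)$] There is a closed manifold $F$ such that $M\times F$ is affine if and only if $TM$ is stably flat.
\item[$(2)$] There is a closed manifold $F$ such that $M\times F$ is complex affine if and only if $TM$ is stably complex flat.
\end{itemize}
More precisely, suppose $E=TM\oplus\R^s$ has real rank $r$ and carries a flat real, respectively complex, structure with holonomy $\rho$. Then one may take
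\begin{gather*}
F=S^{m+r}\times T^{2m+2},\qquad\text{respectively}\qquad F=S^{m+r}\times Y^{4m+2},
\end{gather*}
and the holonomy of $M\times F$ restricts on $\pi_1(M)$ to $\operatorname{Id}\oplus\rho$.
\end{thm}

\begin{proof}
The conditions are necessary by Lemma~\ref{lem;nec}. For the converse, let $n=2m+1$ and embed $M$ in $\R^n$ with normal bundle $\nu$. Let $W$ be the total space of $\nu$, and let $\iota\colon W\to\R^n$ identify it with a tubular neighborhood. Choose metrics on $\nu$ and $E$, and put $f(u)=|u|^2-2$ for $u\in W$. By Theorem~\ref{thm;trans} there is a local diffeomorphism $\theta\colon W\to\R^n$ with $\xi_\theta f>0$ on the boundary of the compact disc bundle $W_0=\{f\leq0\}$.

Let $U$ be the total space of $\nu\oplus E$, regarded as the pullback of the flat bundle $E$ to $W$. Put $h(u,e)=|e|^2$ and
\begin{gather*}
P=\{f+h=0\}\subset U.
\end{gather*}
This is the sphere bundle of $\nu\oplus E=\nu\oplus TM\oplus\R^s$, which is a trivial bundle of rank $m+r+1$. Hence $P\cong M\times S^{m+r}$.

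The flow of the horizontal field $\xi_\theta$ is linear on the fibers of $U\to W$, so $\xi_\theta h$ is a quadratic form on each fiber. There is therefore a constant $C$ with $|\xi_\theta h|\leq Ch$ over $W_0$. Since $\mathcal Eh=2h$ and $\mathcal Ef=0$, and since $h=|f|$ on $P$, we have
\begin{gather*}
(\xi_\theta+\mu\mathcal E)(f+h)\geq\xi_\theta f+(2\mu-C)\,|f|\qquad\text{on }P.
\end{gather*}
The function $\xi_\theta f$ is bounded on $W_0$ and positive on a neighborhood of $\partial W_0$. Outside that neighborhood $|f|$ is bounded below by a positive constant. So the right hand side is positive everywhere once $\mu$ is large.

By Lemma~\ref{lem;slice}, $P$ has a slice with $N=4m+2$ and $\dim A=2m+2$, and Lemma~\ref{lem;real} gives (1). In the complex case $r$ is even, so $\dim P=2m+r$ is even, and Theorem~\ref{thm;complex} gives (2).
\end{proof}

\begin{cor} \label{cor;sc}
For a closed simply connected manifold $M$ the following are equivalent:
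\begin{itemize}\itemsep=0pt
\item $M$ is stably parallelizable.
\item $M\times T^k$ is affine for some $k$.
\item $M$ is a direct factor of a closed complex affine manifold.
\end{itemize}
\end{cor}

\begin{proof}
Flat bundles over $M$ are trivial, so this follows from Lemma~\ref{lem;nec} and Theorem~\ref{thm;par}.
\end{proof}

\begin{ex}
Homotopy spheres are stably parallelizable \cite[Theorem~3.1]{KM}, so every exotic sphere becomes affine after multiplication by a torus. Closed orientable three-manifolds are parallelizable, so for each of them $M\times T^5$ is affine and $M\times T^4$ is projective. This includes $\R\mathrm P^3\#\R\mathrm P^3$, which itself has no projective structure \cite{CG}.
\end{ex}

\begin{cor} \label{cor;groups}
For every finitely presented group $\pi$, there is a closed affine $10$-manifold with diagonal holonomy and fundamental group $\pi\times\Z^6$, and there is a closed complex affine manifold with fundamental group $\pi\times\Gamma^{10}$. Every finite connected simplicial complex is a retract of a closed affine manifold with diagonal holonomy, and of a closed complex affine manifold.
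\end{cor}

\begin{proof}
Embed a finite $2$-complex with fundamental group $\pi$ in $\R^5$. The boundary of a smooth regular neighborhood is a stably parallelizable four-manifold, and its fundamental group is $\pi$ by general position. For the last statement, embed the complex in an even dimensional Euclidean space. The double of a smooth regular neighborhood is a closed hypersurface in Euclidean space of one higher dimension, and it retracts onto the complex. Now apply Theorem~\ref{thm;par}.
\end{proof}

\begin{cor} \label{cor;asph}
Every finite aspherical simplicial complex is a retract of a closed aspherical affine manifold, and of a closed aspherical complex affine manifold.
\end{cor}

\begin{proof}
Let $X\subset\R^m$, with $m$ even, be a smooth regular neighborhood of the complex. We use the reflection group trick of Davis, \cite{D1} and \cite[Chapter~11]{D2}. The cells dual to the vertices of a smooth flag triangulation of $\partial X$ make $X$ a smooth manifold with corners. If $h_1,\ldots,h_k$ are defining functions for these faces, the closed manifold obtained by reflecting $X$ in them under $(\Z/2)^k$ is
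\begin{gather*}
M=\big\{(p,y)\in X\times\R^k\,\big|\,y_i^2=h_i(p)\text{ for all }i\big\},
\end{gather*}
and Davis' theorem states that $M$ is aspherical when $X$ is. The projection $M\to X$ has the continuous section $y_i=\sqrt{h_i}$, so $M$ retracts onto the complex. The equations cut out $M$ transversally in an open subset of $\R^{m+k}$, so $M$ is stably parallelizable. By Theorem~\ref{thm;par}, the aspherical manifolds $M\times T^{m+2}$ and $M\times Y^{2m+2}$ are as required.
\end{proof}

For example, the Baumslag--Solitar group $\big\langle a,b\,|\,ab^2a^{-1}=b^3\big\rangle$ has a finite classifying space, so there are closed aspherical complex affine manifolds whose fundamental group is not residually finite.

In the stably trivial case we can also prescribe the homotopy class of the almost complex structure.

\begin{prop}
Let $J_0$ be an almost complex structure on $M$ such that $(TM,J_0)$ is stably trivial as a complex bundle. Then the product almost complex structure on $M\times Y^{2m+2}$ is homotopic to one which is parallel for a flat torsion free connection.
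\end{prop}

\begin{proof}
Let $N=2m+2$, let $\mathfrak g$ be the Lie algebra of $G$, and let $d=m/2+2N$. Both the product structure and the structure of Theorem~\ref{thm;par} lift to $G^N$-invariant almost complex structures on $M\times G^N$. These are the same as complex structures on the bundle $TM\oplus\mathfrak g^N$ over $M$. The first is stably trivial of complex rank greater than $m/2$, so it is pulled back from $\CC^d$ by some real trivialization. The second is pulled back by the trivialization $dD$. It thus suffices to show that $dD$ can be placed in any homotopy class of real trivializations.

Split $\R^N=A'\oplus A$. By equation~\eqref{eq;D}, $dD$ is block triangular, and its diagonal blocks are $d\Phi$ and constant isomorphisms. The polar frames used in equation~\eqref{eq;dPhi} are homotopic to constant frames, since the angles $\theta_j$ are globally defined real functions. In these frames $d\Phi$ is again block triangular. Shrinking the off-diagonal blocks to zero, we see that $dD$ is homotopic to the direct sum of a constant isomorphism with
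\begin{gather*}
TM\oplus\R\to\R^{m+1},\qquad(\dot p,\dot\tau)\mapsto d\theta(\dot p+\dot\tau\xi_\theta).
\end{gather*}
The constant isomorphism and the identifications involved do not depend on $\iota$. By Theorem~\ref{thm;trans} the displayed map is homotopic to $d\iota$ along $M\times\{0\}$, and by Hirsch's theorem $d\iota$ may be chosen in any homotopy class of trivializations of $TM\oplus\R$. Finally, the map $[M,\mathrm O(m+1)]\to[M,\mathrm O(2d)]$ is onto, because $\mathrm O(2d)/\mathrm O(m+1)$ is $m$-connected.
\end{proof}

\section{Commuting vector fields} \label{sec;actions}

For a smooth action of $\R^m$ on $M$, let $X_u$ denote the vector field generated by $u\in\R^m$. Zung and Minh \cite{ZM} call the action \emph{totally hyperbolic} if it is nondegenerate of toric degree zero. In view of their normal form theorem, this means that the action is faithful, and that near every point there are coordinates $y_1,\ldots,y_m$, a basis $u_1,\ldots,u_m$ of $\R^m$ and an integer $\ell\geq0$ with
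\begin{gather} \label{eq;normal}
X_{u_i}=y_i\frac{\partial}{\partial y_i}\quad\text{for }i\leq\ell,\qquad X_{u_i}=\frac{\partial}{\partial y_i}\quad\text{for }i>\ell.
\end{gather}
They constructed such actions on closed surfaces and conjectured that every closed manifold has one. Bouloc \cite{Bo} constructed examples on $S^3$ and $\R\mathrm P^3$.

\begin{thm} \label{thm;ZM}
Every closed stably parallelizable manifold has a totally hyperbolic action. Conversely, if $M$ has a totally hyperbolic action, then $TM$ is stably isomorphic to a direct sum of real line bundles.
\end{thm}

\begin{proof}
Let $x\colon M\to\R^N$ be the slice of Theorem~\ref{thm;par}. The generators of the diagonal action of $\R^N$ pull back under $\Phi$ to commuting $A$-invariant vector fields on $M\times A$, which are complete because $M$ is compact. This gives an action of $\R^N$ on $M\times A$ for which $\Phi$ is equivariant and $A$ acts by translations. It descends to an action of $\R^N/A\cong\R^m$ on $M$.

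Since $\Phi$ is open, there is a point $p$ at which no $x_i$ vanishes. If $u\in\R^N$ fixes $p$, then it sends $(p,0)$ to $(p,a)$ for some $a\in A$. Thus $u\cdot x(p)=a\cdot x(p)$, and so $u=a$. Hence the action of $\R^N/A$ is faithful.

Now let $p$ be arbitrary and let $I=\{i\,|\,x_i(p)=0\}$. Since $A$ acts locally freely at $x(p)$, it meets the coordinate subspace $\R^I$ trivially. So there is a set of indices $I'$, disjoint from $I$, such that $A$ projects isomorphically onto $\R^{I'}$. Near $x(p)$, the affine subspace $\{x_i=x_i(p)\text{ for }i\in I'\}$ is a transversal to the orbits of $A$, and moving along these orbits identifies it with a neighborhood of $p$ in $M$. The vectors $e_i$ with $i\notin I'$ form a basis of $\R^N/A$, and their generators $x_i\,\partial/\partial x_i$ are tangent to this transversal. We obtain equation~\eqref{eq;normal} by taking $y_i=x_i$ for $i\in I$ and $y_i=\log|x_i|$ for $i\notin I\cup I'$.

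For the converse, given $u\in\R^m$, let $H_u$ be the set of zeros of $X_u$ at which the linearization has eigenvalues $1,0,\ldots,0$. In a chart as in equation~\eqref{eq;normal}, $H_u$ is $\{y_i=0\}$ if $u=u_i$ with $i\leq\ell$, and is empty otherwise. So the non-empty $H_u$ form a finite family $H_1,\ldots,H_k$ of closed embedded hypersurfaces with normal crossings. Write $H_i$ as the transverse zero set of a section $\sigma_i$ of a real line bundle $L_i$, and choose a connection on each $L_i$. The bundle map
\begin{gather*}
TM\oplus\R^k\to L_1\oplus\cdots\oplus L_k,\qquad(X,c)\mapsto\big(\nabla_X\sigma_i-c_i\sigma_i\big)_{i=1}^k,
\end{gather*}
is onto because the crossings are normal, so its kernel has rank $m$. Each $X_u$ is tangent to each $H_i$, so $\nabla_{X_u}\sigma_i=c_i(u)\sigma_i$ for unique smooth functions $c_i(u)$. Then $u\mapsto(X_u,c(u))$ maps the trivial bundle $\R^m$ to the kernel. This map is injective at every point $p$. Indeed, if $X_u(p)=0$, then by equation~\eqref{eq;normal} $u$ is a combination of those $u_i$ with $i\leq\ell$ and $y_i(p)=0$, and its coefficients are the corresponding entries of $c(u)$ at $p$. We conclude that
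\begin{gather*}
TM\oplus\R^k\cong\R^m\oplus L_1\oplus\cdots\oplus L_k.\qedhere
\end{gather*}
\end{proof}

\begin{cor}
Every closed orientable three-manifold has a totally hyperbolic action. A closed simply connected manifold has one if and only if it is stably parallelizable. In particular, $\CC\mathrm P^2$ has none.
\end{cor}

\begin{proof}
Real line bundles on a simply connected manifold are trivial, and $w_2\big(\CC\mathrm P^2\big)\neq0$.
\end{proof}

We close with two questions that the method leaves open. We do not know whether the sphere can be omitted from the factor $F$ in Theorem~\ref{thm;main} when $M$ is not stably parallelizable. It would also be interesting to know how many circles, or how many Inoue surfaces, are really needed in Theorem~\ref{thm;par}. By Examples~\ref{ex;sphere} and~\ref{ex;evensphere}, one of either suffices for the six-sphere.

\end{document}
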